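\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\X{\mathbb{X}}
\def\Y{\mathbb{Y}}
\def\O{\mathcal{O}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cT{\mathcal{T}}
\def\bA{\mathbf{A}}
\def\bD{\mathbf{D}}
\def\bF{\mathbf{F}}
\def\bG{\mathbf{G}}
\def\bH{\mathbf{H}}
\def\sD{\mathsf{D}}
\def\sF{\mathsf{F}}
\def\sL{\mathsf{L}}
\def\sN{\mathsf{N}}
\def\Hom{\mathrm{Hom}}
\def\Art{\mathrm{Art}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\para}[1]{\par\vspace{.15in}\noindent\textbf{#1.}\ }

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Symplectic monodromy of simple elliptic singularities]{Weighted Projective Lines and the Symplectic Monodromy of Simple Elliptic Singularities}
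\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the symplectic monodromy of a simple elliptic surface singularity of type $\widetilde E_6$, $\widetilde E_7$ or $\widetilde E_8$ is injective: the elliptic Artin group embeds in the symplectic mapping class group of the Milnor fibre. The same holds in all higher dimensions, except possibly for $\widetilde E_6$ in four variables. The proof realizes the group by spherical twists on the cotangent bundle of a weighted projective line of genus one, and rests on the description of the sheaves of each slope by cyclic quivers.
\end{abstract}

\maketitle

\noindent\textbf{Introduction.} The Milnor fibre $W$ of an isolated hypersurface singularity is a symplectic manifold. Parallel transport over the complement of the discriminant therefore defines a homomorphism
$$\rho:\ \pi_1(\text{complement of the discriminant})\longrightarrow \pi_0\,\mathrm{Symp}(W,\partial W),$$
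the \textit{symplectic monodromy}, whose study was proposed by Arnold \cite{A}. The basic question is whether $\rho$ is injective, that is, whether the discriminant accounts for all relations between Dehn twists in vanishing cycles. For curves the answer is negative in general (Wajnryb \cite{W}). For surfaces the smooth monodromy has a large kernel, since the square of a Dehn twist is smoothly isotopic to the identity (see \cite{Se3}).

Khovanov and Seidel \cite{KS} proved that $\rho$ is injective for singularities of type $A$ when $\dim_\C W\geq2$. The other simple singularities are covered by the theorems on spherical twists of Brav and Thomas \cite{BT} in dimension two, and of Qiu and Woolf \cite{QW} and Nordskova and Volkov \cite{NV} in general. There are also results on particular subgroups, such as affine braid groups of type $A$ (\cite{IUU}, \cite{GTW}) and groups generated by two Dehn twists (\cite{Ke}). To our knowledge, $\rho$ was not known to be injective for any singularity which is not simple.

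In this paper we settle the question for the next class in Arnold's list, the simple elliptic singularities. The source of $\rho$ is then the \textit{elliptic Artin group} (see \cite{vdL}, \cite{Y}). Our main result (Theorem~\ref{T:main}) is that $\rho$ is injective for $\widetilde E_6$, $\widetilde E_7$ and $\widetilde E_8$ in any number $m\geq3$ of variables, apart from the case of $\widetilde E_6$ with $m=4$, which we leave open. We also embed these groups in Garside groups, solve their word problem and compute their centres. The search for Garside structures on them is discussed in \cite{N}.

The idea comes from Schiffmann's realization of quantum elliptic algebras in the Hall algebra of a weighted projective line $\X$ of genus one \cite{S}. To prove that this realization is faithful, he sorts sheaves by slope, and uses mutations to identify the sheaves of any slope with torsion sheaves, hence with representations of cyclic quivers. We apply the same principle to the elliptic Artin group, which acts by spherical twists on the cotangent bundle of $\X$ (for this action see also \cite{STW}). The subcategories of $D^b(Coh(\X))$ generated by exceptional sequences form a poset of noncrossing partitions (see \cite{BBNS}). It is not a lattice, so the usual normal form arguments do not apply. However, every missing intersection lies in a single slope, where it can be computed with cyclic quivers.

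Three further ideas are borrowed. We complete the poset, one slope at a time, as McCammond and Sulway \cite{MS} do for affine Artin groups (see also \cite{PS}). We read normal forms off an internal grading, as Licata and Queffelec \cite{LQ} do in types $A$, $D$, $E$; the new difficulty is that the normal form of an element of our group passes through elements outside it. Finally, we label loops around the discriminant by means of critical values, following Looijenga, Deligne and Bessis \cite{Be2}. This is possible here thanks to a theorem of Hertling and Roucairol \cite{HR}.

\section{Simple elliptic singularities}

\para{1.1} The singularities $\widetilde E_6$, $\widetilde E_7$, $\widetilde E_8$ in $m\geq3$ variables are the members of the one-parameter $\mu$-constant families through
\begin{equation}\label{E:BP}
z_1^{p_1}+z_2^{p_2}+z_3^{p_3}+z_4^2+\cdots+z_m^2,\qquad (p_1,p_2,p_3)=(3,3,3),\ (2,4,4),\ (2,3,6).
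\end{equation}
The Milnor number is $n=p_1+p_2+p_3-1$. Each family has a global unfolding $(f_t)_{t\in M}$ with base $M=\C^{n-1}\times\mathbb H$, where the upper half plane $\mathbb H$ carries the modulus and the first coordinate $t_1$ is the constant term (\cite{HR}, \S4.2). Let $M^{reg}$ be the set of $t$ for which $0$ is a regular value of $f_t$. The elliptic Artin group is
$$\Art=\pi_1(M^{reg}).$$
It does not depend on $m$. As base point we use the contractible set on which all critical values have negative real part.

By Looijenga \cite{Lo}, the map $M^{reg}\to\mathbb H$ is a locally trivial fibration. Moreover, $M^{reg}$ is stable under an action of $\C^*$ with positive weights on $\C^{n-1}$. Hence $\Art$ is also the fundamental group of the local discriminant complement of each member of the family.

\para{1.2} Let $M^{gen}$ be the set of $t$ for which $f_t$ has $n$ distinct critical values. Take $t\in M^{gen}$ and a distinguished system of paths from the critical values to a large positive number. We obtain a \textit{distinguished basis} $(\delta_1,\ldots,\delta_n)$ of the Milnor lattice, defined up to signs. We also obtain \textit{meridians} $g_1,\ldots,g_n\in\Art$: the loop $g_i$ is described by $f_t-c$ as $c$ travels around the $i$-th path.

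\begin{theo}[\cite{J}; \cite{HR}, Theorem 7.1]\label{T:HR}
The map sending $t$ to the set of critical values of $f_t$ makes $M^{gen}$ a covering of the space of configurations of $n$ points in $\C$. For a fixed configuration and a fixed system of paths, $t\mapsto(\pm\delta_1,\ldots,\pm\delta_n)$ is a bijection from the fibre onto the set of distinguished bases modulo signs.
\end{theo}

\begin{lem}\label{L:mer}
The meridians $g_1,\ldots,g_n$ generate $\Art$, and they depend only on $(\pm\delta_1,\ldots,\pm\delta_n)$.
\end{lem}
\begin{proof}
Forgetting $t_1$ maps $M^{reg}$ onto the contractible manifold $\C^{n-2}\times\mathbb H$, with a continuous section on which the critical values have negative real part. Away from a hypersurface of the target, this map is a fibration in lines with $n$ punctures. The fundamental group of this fibration surjects onto $\Art$. It is generated by the fibre and the section, and loops in the section are trivial in $\Art$. This proves the first assertion.

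Any two configurations equipped with systems of paths are isotopic, and lifting an isotopy to $M^{gen}$ changes neither the $\delta_i$ nor the $g_i$. We may thus fix the configuration and the paths. The basis then determines $t$, by Theorem~\ref{T:HR}.
\end{proof}

\para{1.3} Let $W$ be the Milnor fibre and $d=m-1$ its complex dimension. The symplectic monodromy $\rho:\Art\to\pi_0\mathrm{Symp}(W,\partial W)$ sends $g_i$ to the Dehn twist in the Lagrangian vanishing sphere $V_i$. Deforming the modulus identifies the homomorphisms $\rho$ of the various members of a family, so we may work with (\ref{E:BP}). We order paths as in \cite{Se1}, \S16. An elementary change of paths then replaces
\begin{equation}\label{E:Hur}
(g_i,g_{i+1})\quad\text{by}\quad(g_ig_{i+1}g_i^{-1},g_i).
\end{equation}

\section{Weighted projective lines of genus one}

\para{2.1} Let $\X$ be a complex weighted projective line of genus one (\cite{GL}). Its weights $(p_1,\ldots,p_r)$ are one of the triples in (\ref{E:BP}), or $(2,2,2,2)$. Let $p$ be their least common multiple, and set $n=2+\sum_i(p_i-1)$ and $\cD=D^b(Coh(\X))$. The twist $\tau$ by the canonical bundle $\omega$ has order $p$, and $\tau[1]$ is the Serre functor. The line bundles $\O(\vec x)$ with $0\leq\vec x\leq\vec c$ form a full exceptional sequence $(E_1,\ldots,E_n)$, with $E_1=\O$ and $\Hom(E_1,E_i)\neq0$ for all $i$. Their sum is a tilting sheaf, whose endomorphism algebra is the canonical algebra $\Lambda$.

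\begin{theo}[\cite{GL}, \cite{LM1}, \cite{LM2}]\label{T:LM}
Every indecomposable object of $\cD$ is a shift of a semistable sheaf. For each $q\in\Q\cup\{\infty\}$, a composition of tubular mutations gives an autoequivalence of $\cD$ taking the torsion sheaves onto the semistable sheaves of slope $q$.
\end{theo}

A \textit{tube} of rank $l$ is a category equivalent to that of nilpotent representations of the cyclic quiver with $l$ vertices. By Theorem~\ref{T:LM}, the semistable sheaves of slope $q$ form a sum of tubes of ranks $p_1,\ldots,p_r$ and of infinitely many tubes of rank one. Let $\cT_{q,1},\ldots,\cT_{q,r}$ be the thick subcategories of $\cD$ generated by the former, and let $\cT_q$ be their sum. We say that an object has slope $q$ if it is a sum of shifts of semistable sheaves of slope $q$.

An indecomposable object of a tube of rank $l$ is exceptional if and only if its length is less than $l$. It has only scalar endomorphisms if and only if its length is at most $l$. If its length equals $l$ we call it \textit{imaginary}; its class is then $\tau$-invariant. The Riemann-Roch formula reads
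$$\sum_{k=0}^{p-1}\chi(\tau^kE,F)=\mathrm{rk}(E)\deg(F)-\mathrm{rk}(F)\deg(E).$$
For a class $x$ of objects we write ${}^\perp x=\{F\,|\,\Hom^*(F,x)=0\}$, and we define $x^\perp$ similarly. Applying the formula to indecomposable summands gives the following.

\begin{lem}\label{L:RR}
If $I$ is an imaginary sheaf of slope $q$, then all objects of ${}^\perp I$ and of $I^\perp$ have slope $q$.
\end{lem}

\para{2.2} A pair $(E,F)$ of exceptional objects is exceptional if $F\in{}^\perp E$. Its mutation is $(L_EF,E)$, where $L_EF$ is the cone of $\Hom^*(E,F)\otimes E\to F$. Let $\sN$ be the set of thick subcategories of $\cD$ generated by exceptional sequences, including $0$.

\begin{prop}[\cite{CB}, \cite{Me1}, \cite{Me2}]\label{P:exc}
If $x\in\sN$ then ${}^\perp x$ and $x^\perp$ belong to $\sN$. Any two exceptional sequences generating $x$ are related by mutations and shifts.
\end{prop}

For $x=\cD$ this is Meltzer's theorem. The other cases reduce to quivers, because the orthogonal of an exceptional object is the derived category of a hereditary algebra.

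\vspace{.1in}
\noindent\textbf{Definition.} Let $\bA$ be the group generated by the set $\sN$, with the relations $x\cdot y=\la x,y\ra$ for $y\subset{}^\perp x$. Here $\la x,y\ra$ is the thick subcategory generated by $x$ and $y$. We write $\Delta$ for the generator $\cD$.
\vspace{.1in}

By Proposition~\ref{P:exc}, the group $\bA$ is equally presented by generators $a_E=\la E\ra$, indexed by exceptional objects up to shift, and relations
\begin{equation}\label{E:dual}
a_Ea_F=a_{L_EF}\,a_E\qquad\text{for each exceptional pair }(E,F).
\end{equation}
It is generated by $a_{E_1},\ldots,a_{E_n}$, whose product is $\Delta$.

\para{2.3} Since $Coh(\X)$ is hereditary, the sheaves in a thick subcategory of $\cD$ generate it, and they are closed under kernels, cokernels and extensions.

\begin{lem}\label{L:brick}
A thick subcategory $x\subset\cD$ containing no imaginary sheaf belongs to $\sN$.
\end{lem}
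\begin{proof}
Let $e$ be generated by a maximal exceptional sequence in $x$. Then $x=\la x',e\ra$, where $x'=x\cap e^\perp$ contains no exceptional object. If $x'\neq0$, choose a tube meeting $x'$, and a nonzero sheaf of $x'$ of minimal length in that tube. It has only scalar endomorphisms and is not exceptional. So it is imaginary, a contradiction.
\end{proof}

Let $\cT$ be one of the $\cT_{q,i}$. We call a thick subcategory of $\cT$ \textit{big} if it contains an imaginary sheaf, and \textit{small} otherwise. The class of an imaginary sheaf lies in the radical of the Euler form of $\cT$, while the Euler form of an element of $\sN$ is nondegenerate. Hence the small subcategories are exactly those which belong to $\sN$. The next lemma is known (see \cite{Di}).

\begin{lem}\label{L:tube}
Every thick subcategory $x\subset\cT$ is admissible in $\cT$. Its two orthogonals in $\cT$ are small if $x$ is big, and big if $x$ is small.
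\end{lem}
\begin{proof}
We take orthogonals in $\cT$. A small $x$ is admissible, and its orthogonals are big since $\cT\notin\sN$. Let $x$ be big, and write $x=\la x',e\ra$ as above. The simple objects of the abelian category of sheaves in $x'$ are imaginary. There is a nonzero map between any two imaginary sheaves of a tube, so $x'$ is generated by a single one, say $I$.

Let $s$ be the small subcategory generated by the simple objects of the tube other than the top of $I$. By Serre duality, an indecomposable sheaf lies in ${}^\perp s$ if and only if it has the same top and socle as $I$. Thus $x'={}^\perp s=(\tau^{-1}s)^\perp$ is admissible, and so is $x$. Finally, $x^\perp\subset s$ is small, and so is ${}^\perp x=\tau^{-1}(x^\perp)$.
\end{proof}

\section{Twists on the cotangent bundle}

\para{3.1} Let $\Y$ be the total space of $\omega$, with $\C^*$ scaling the fibres, and let $\sigma:\X\to\Y$ be the zero section. Let $\cC$ be the bounded derived category of equivariant coherent sheaves on $\Y$ with support on $\X$. By the Koszul resolution, $\sigma_*$ embeds $\cD$ as a full subcategory of $\cC$. If $\la1\ra$ is the twist by a suitable generating character of $\C^*$, then for $E,F\in\cD$ we have
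\begin{equation}\label{E:hom}
\Hom^j(E,F\la1\ra)=\Hom^{2-j}(F,E)^*,\qquad \Hom^*(E,F\la k\ra)=0\quad(k\neq0,1).
\end{equation}
Thus the $\cD\la k\ra$ form a semiorthogonal decomposition of $\cC$. We denote the components of an object $G$ by $G_k\la k\ra$, with $G_k\in\cD$. Let $\cC_{\geq k}$ and $\cC_{\leq k}$ be the subcategories generated by the $\cD\la l\ra$ with $l\geq k$ and with $l\leq k$. For $G\in\cC_{\geq k}$ and $F\in\cD$ we have
\begin{equation}\label{E:low}
\Hom^*(G,F\la k\ra)=\Hom^*(G_k,F).
\end{equation}
By adjunction, $G_k$ is then a weight component of $L\sigma^*G$.

For $d\geq2$ let $B_d=\Lambda\oplus\Lambda^*[-d]$ be the trivial extension algebra, with $\Lambda^*$ in degree $d$ and of weight one. By (\ref{E:hom}), the Ext-algebra of $\bigoplus_iE_i$ on $\Y$ is $B_2$. It is formal, since degree is twice the weight. So $\cC$ is the category of perfect weight-graded dg modules over $B_2$. As derived equivalences extend to trivial extensions (\cite{Ri}), the autoequivalences of Theorem~\ref{T:LM} extend to autoequivalences of $\cC$ commuting with $\la1\ra$.

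\para{3.2} An exceptional object $E\in\cD$ is spherical on $\Y$. It defines an autoequivalence of $\cC$ (\cite{ST})
$$T_E(G)=\mathrm{Cone}\Big(\bigoplus_k\Hom^*(E\la k\ra,G)\otimes E\la k\ra\to G\Big),$$
which commutes with $\la1\ra$. By (\ref{E:hom}) we have $T_EE=E\la-1\ra[-1]$, and $T_EF=L_EF$ for $F\in\cD\cap{}^\perp E$. Since $T_ET_FT_E^{-1}\simeq T_{T_EF}$, the twists satisfy (\ref{E:dual}). So $\bA$ acts on the isomorphism classes of objects of $\cC$, and on its thick subcategories. We write $T_x$ for the action of $x\in\sN$.

\begin{lem}\label{L:Tx}
For $x\in\sN$ we have, with orthogonals taken in $\cD$,
$$T_x(\cC_{\geq1})=\la x,\cC_{\geq1}\ra,\qquad T_x(\cC_{\leq0})=\la\cC_{\leq-1},x^\perp\ra.$$
Moreover, $\Delta(E)\simeq\tau E\la-1\ra$ for every exceptional $E\in\cD$.
\end{lem}
\begin{proof}
On ${}^\perp x$ the functor $T_x$ is left mutation through $x$, so $T_x({}^\perp x)=x^\perp$. An exceptional object $E\in x$ is the last term of some exceptional sequence generating $x$. Mutating it through the other terms gives $S_xE$, where $S_x$ is the Serre functor of $x$. Hence $T_xE\simeq S_xE\la-1\ra[-1]$, which proves the last assertion. It also shows that $T_x(\cD)$ is generated by $x\la-1\ra$ and $x^\perp$, and the two formulas follow.
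\end{proof}

\para{3.3} Let $\cC_d$ be the category of perfect dg modules over $B_d$, without weights. In particular, $\cC_2$ is the bounded derived category of coherent sheaves on $\Y$ with support on $\X$. Collapsing the two gradings gives an exact functor $\pi:\cC\to\cC_d$ which intertwines the twists and satisfies
\begin{equation}\label{E:coll}
\Hom^j(\pi G,\pi G')=\bigoplus_k\Hom^{j-k(d-2)}(G,G'\la k\ra).
\end{equation}

\section{Main theorems}

\para{4.1} The first two results concern any weighted projective line of genus one. They are proved in Sections 6 and 7.

\begin{theo}\label{T:graded}
If $a\in\bA$ satisfies $a(\cC_{\geq1})=\cC_{\geq1}$, then $a=1$. In particular, $\bA$ acts faithfully on $\cC$.
\end{theo}

Let $\cB$ be a minimal, strictly unital $A_\infty$-category with objects $E_1,\ldots,E_n$ and underlying algebra $B_d$. The twists $T_{E_i}$ and their inverses act on twisted complexes over $\cB$.

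\begin{theo}\label{T:ungraded}
Let $w$ be a word in the $T_{E_i}^{\pm1}$ and let $a$ be the corresponding element of $\bA$. Suppose that $w(E_i)\simeq E_i$ over $\cB$ for all $i$.
\begin{enumerate}
\item[i)] If $d\geq3$ and $\cB=B_d$ has no higher products, then $a=1$.
\item[ii)] If $d=2$, with arbitrary higher products, then $a$ is a power of $\Delta^p$.
\end{enumerate}
\end{theo}

\para{4.2} Now let $\X$ have the weights $(p_1,p_2,p_3)$ of a simple elliptic singularity. The following results are proved in Section 8.

\begin{theo}\label{T:main}
The elliptic Artin group $\Art$ is isomorphic to $\bA$. For a simple elliptic singularity in $m\geq3$ variables, with $m\neq4$ in type $\widetilde E_6$, the symplectic monodromy
$$\rho:\Art\to\pi_0\,\mathrm{Symp}(W,\partial W)$$
is injective.
\end{theo}

\begin{cor}\label{C:main}
The group $\Art$ embeds in the group of an infinite Garside germ. Its word problem is solvable, and its centre is infinite cyclic, generated by $\Delta^p$.
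\end{cor}

\section{A Garside group}

\para{5.1} A \textit{germ} is a set $\sL$ with a partially defined unital product, such that $(xy)z$ is defined exactly when $x(yz)$ is, the two being then equal. Let $G(\sL)$ be the group generated by $\sL$ with these products as relations. We say that $\sL$ is \textit{Garside} if
\begin{enumerate}
\item[i)] it is cancellative, and has an additive length $\sL\to\N$ vanishing only at the unit;
\item[ii)] it is a lattice for left divisibility and for right divisibility, with the same greatest element $\Delta$.
\end{enumerate}
We denote the unit of a germ by $0$, write $\wedge$ and $\vee$ for the left meet and join, and define $\partial x$ by $x\cdot\partial x=\Delta$.

\begin{theo}[\cite{DDGKM}, Chapters V and VI; see also \cite{Be1}]\label{T:nf}
If $\sL$ is Garside, each element of $G(\sL)$ has a unique normal form $\Delta^kx_1\cdots x_l$, where $k\in\Z$, $x_j\in\sL\setminus\{0,\Delta\}$ and $\partial x_j\wedge x_{j+1}=0$.
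\end{theo}

Let $\sF_{q,i}$ be the set of thick subcategories of $\cT_{q,i}$, and let $\sF_q=\prod_i\sF_{q,i}$ be the set of thick subcategories of $\cT_q$. Put $x\cdot y=\la x,y\ra$ when $y\subset{}^\perp x$. By Lemma~\ref{L:tube} these are Garside germs. Both divisibility orders are inclusion, the rank of $K_0$ is a length, and the complement in $\sF_q$ is $\partial_qx=\cT_q\cap{}^\perp x$. We call $x\in\sF_q$ \textit{small} or \textit{big} if all its components are so, and \textit{mixed} otherwise.

\para{5.2} For $x\in\sF_q$ define a thick subcategory of $\cD$ by
$$\widehat x=\begin{cases}(\partial_qx)^\perp&\text{if $x$ is big},\\ x&\text{otherwise.}\end{cases}$$
In all cases $\widehat x\subset(\partial_qx)^\perp$ and $\widehat x\cap\cT_q=x$, and $x\mapsto\widehat x$ is an embedding of posets. Moreover, $\widehat x\in\sN$ if and only if $x$ is not mixed. Let $\sL$ be the union of $\sN$ and of the images of all the $\sF_q$, ordered by inclusion. We regard each $\sF_q$ as a subset of $\sL$.

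Define $\partial:\sL\to\sL$ by $\partial x={}^\perp x$ on $\sN$, and by $\partial_q$ on $\sF_q$. The two rules agree on big elements by construction. They agree on small ones because ${}^\perp x=(\tau^{-1}x)^\perp$ and $\partial_q^2=\tau^{-1}$, by Serre duality. We have $\partial^2=\tau^{-1}$ on all of $\sL$.

\begin{lem}\label{L:comp}
Let $x\in\sL$. If all objects of $x$ have slope $q$, then $x\subset\cT_q$ and $x\in\sF_q$. If $x$ contains an imaginary sheaf of slope $q$, then $x\in\sF_q$. Two comparable elements of $\sL$ lie together in $\sN$ or in some $\sF_q$.
\end{lem}
\begin{proof}
The first two assertions are clear for mixed $x$, so let $x\in\sN$. The first holds because exceptional sheaves of slope $q$ lie in $\cT_q$. For the second, Lemma~\ref{L:RR} and the first show that ${}^\perp x$ is a small element of $\sF_q$, so that $x$ is a big one. It follows that any element comparable with a mixed element of $\sF_q$ lies in $\sF_q$.
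\end{proof}

In particular, $\partial$ is an anti-automorphism of the poset $\sL$.

\begin{prop}\label{P:germ}
The poset $\sL$ is a lattice, and each $\sF_q$ is a sublattice. The product $x\cdot y=x\vee y$, defined for $y\subset\partial x$, makes $\sL$ a Garside germ. It extends the products of $\sN$ and of the $\sF_q$.
\end{prop}
\begin{proof}
Let $x,y\in\sF_q$, and let $z\in\sL$ be contained in $\widehat x\cap\widehat y$. The subcategories $\partial_qx$ and $\partial_qy$ generate $\partial_q(x\cap y)$, so $z\subset(\partial_q(x\cap y))^\perp$. If $x\cap y$ is big, this says that $z\subset\widehat{x\cap y}$. Otherwise $\partial_q(x\cap y)$ contains an imaginary sheaf. Then $z\subset\cT_q$ by Lemmas~\ref{L:RR} and \ref{L:comp}, and so $z\subset x\cap y$. Thus meets in $\sF_q$ are meets in $\sL$.

If $x,y\in\sL$ lie in no common $\sF_q$, then $x\cap y$ contains no imaginary sheaf by Lemma~\ref{L:comp}. So it belongs to $\sN$ by Lemma~\ref{L:brick}, and is their meet. The assertions on joins follow by applying $\partial$.

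The product clearly extends the given ones. Since $\partial(x\vee y)=\partial x\wedge\partial y$, either bracketing of $xyz$ is defined exactly when $xy$, $xz$ and $yz$ are all defined. So $\sL$ is a germ. By Lemma~\ref{L:comp}, every inclusion $x\subset z$ and every product $xy=z$ takes place inside $\sN$ or inside some $\sF_q$. Computing there with admissible subcategories, we see that $x\subset z$ implies that $x$ divides $z$ on both sides. We also see that $xy=z$ implies $y=\partial x\wedge z$ and $x=\partial^{-1}y\wedge z$, which gives cancellation.

Finally, define the length as $r\cdot\mathrm{rk}\,K_0(x)$ on $\sN$. On $\sF_q$ define it as $r\cdot\mathrm{rk}\,K_0(x)-(r-2)b(x)$, where $x$ is viewed in $\cT_q$ and $b(x)$ is its number of big components. Both functions are additive and vanish only at $0$. They agree on small elements and take the value $rn$ at $\Delta$. Hence they also agree on big elements.
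\end{proof}

\para{5.3} Put $\sD_q=\sN\cap\sF_q$, and set
$$\bG=G(\sL),\qquad\bF_{q,i}=G(\sF_{q,i}),\qquad\bF_q=G(\sF_q)=\prod_i\bF_{q,i},\qquad\bD_q=G(\sD_q).$$
Let $\bH_{q,i}$ be the group of the germ of small elements of $\sF_{q,i}$, and let $\Delta_i$ be the greatest element of $\sF_{q,i}$.

\begin{lem}\label{L:semi}
We have $\bF_{q,i}=\bH_{q,i}\rtimes\Delta_i^\Z$ and $\bD_q=(\prod_i\bH_{q,i})\rtimes\Delta^\Z$. The natural map $\bD_q\to\bF_q$ is injective.
\end{lem}
\begin{proof}
We treat $\bD_q$; the case of $\bF_{q,i}$ is identical. Form the semidirect product with $\Delta^{-1}y\Delta=\partial^2y$. It maps to $\bD_q$, since $y\Delta=y\cdot\partial y\cdot\partial^2y=\Delta\cdot\partial^2y$ there. For the inverse, send a small $y$ to $y$ and a big $x$ to $\Delta(\partial x)^{-1}$. Two big elements cannot be multiplied. Products $xy$ and $yx$, with $x$ big and $y$ small, are respected because of the relations
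$$\partial x=y\cdot\partial(xy),\qquad\text{respectively}\qquad\partial x=\partial(yx)\cdot\partial^2y,$$
which involve only small elements. Finally, $\bD_q\to\bF_q$ is the identity on each $\bH_{q,i}$ and sends $\Delta$ to $\Delta_1\cdots\Delta_r$.
\end{proof}

\begin{prop}\label{P:tree}
The groups $\bA$ and $\bF_q$ embed in $\bG$, and $\bA\cap\bF_q=\bD_q$. The graph with vertices $\gamma\bA$ and $\gamma\bF_q$, joined by edges $\gamma\bD_q$, is a tree. Here $\gamma\in\bG$ and $q\in\Q\cup\{\infty\}$.
\end{prop}
\begin{proof}
Every product in $\sL$ takes place in $\sN$ or in some $\sF_q$. So $\bG$ is the colimit of the star-shaped diagram formed by the maps $\bA\leftarrow\bD_q\to\bF_q$. By Proposition~\ref{P:germ}, a normal form in $\bF_q$ remains a normal form in $\bG$, so $\bF_q\to\bG$ is injective. By Lemma~\ref{L:semi}, $\bD_q$ then injects into $\bG$, and hence into $\bA$. The diagram is therefore a tree of groups, and Bass-Serre theory applies (\cite{Ser}, I.4).
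\end{proof}

\begin{lem}\label{L:path}
Let $x_1\cdots x_l$ be a normal form in $\bG$ whose product lies in $\bA$, and put $\gamma_j=x_1\cdots x_j$. If $\gamma_j\notin\bA$, there is a slope $q$ such that $\gamma_j\in\bA\bF_q$ and $x_j,x_{j+1}\in\sF_q$.
\end{lem}
\begin{proof}
The vertices $\gamma_s\bA$ trace a closed walk in the tree, based at $\bA$. At step $s$ it stands still if $x_s\in\sN$, and it crosses the vertex $\gamma_{s-1}\bF_q=\gamma_s\bF_q$ if $x_s$ is mixed of slope $q$. Let $a\bF_q$, with $a\in\bA$, be the neighbour of $\bA$ in the direction of $\gamma_j\bA$. The walk must cross this vertex at some step $s\leq j$ and at some step $s'>j$. Then $x_s\cdots x_{s'}$ is the normal form of an element of $\bF_q$. By uniqueness, all its letters lie in $\sF_q$, and so $\gamma_j\in a\bF_q$.
\end{proof}

\section{The graded case}

In this section we prove Theorem~\ref{T:graded}. We attach a set of objects of $\cC$ to each element $\gamma_j$ of Lemma~\ref{L:path}, in such a way that the normal form condition becomes a statement on intersections.

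\para{6.1} Call $G\in\cC$ \textit{rigid} if $\Hom^1(G,G\la k\ra)=0$ for all $k$. Exceptional objects of $\cD$ are rigid, and $\bA$ preserves rigidity. The next lemma allows us to disregard the tubes of rank one.

\begin{lem}\label{L:rigid}
If $G\in\cC_{\geq k}$ is rigid, then no summand of $G_k$ is a shift of a nonzero sheaf in a tube of rank one.
\end{lem}
\begin{proof}
By Theorem~\ref{T:LM} and Section 3.1, we need only consider tubes of torsion sheaves. So it suffices to show that the cohomology sheaves of $L\sigma^*G$ are locally free at the ordinary points of $\X$.

Forget the $\C^*$-action, so that $\mathrm{Ext}^1_\Y(G,G)=0$. The sheaves $\mathcal Ext^j(G,G)$ are supported on the curve $\X$, so the local-to-global spectral sequence degenerates. Hence $\mathcal Ext^1(G,G)$ has no nonzero global section.

Let $U\subset\X$ be an affine open set of ordinary points carrying a nowhere vanishing vector field $\xi$. Then $\Y|_U=U\times\mathbb A^1$. Contracting the Atiyah class of $G$ with $(\xi,0)$ gives an element $\kappa$ of
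$$\mathrm{Ext}^1_{U\times\mathbb A^1}(G,G)=\Gamma(U\times\mathbb A^1,\mathcal Ext^1(G,G)).$$
At the generic point of $U$, the object $G$ is a complex over the principal ideal domain $\C(U)[y]$ with $y$-torsion cohomology. It is thus a sum of shifts of modules $\C(U)[y]/(y^b)$. So over a dense open subset of $U$ it is pulled back from $\mathbb A^1$, and $\kappa$ vanishes there. Hence $\kappa$ has finite support and extends by zero to a global section. It follows that $\kappa=0$.

As $(\xi,0)$ is tangent to the zero section, the Atiyah class of $L\sigma^*G|_U$ vanishes too. This complex is the sum of its shifted cohomology sheaves. Each of them therefore has a connection, and so is locally free.
\end{proof}

\para{6.2} For $a\in\bA$, let $u(a)$ be the set of rigid objects of $a(\cC_{\geq1})$. We now extend $u$ to the set $\bigcup_q\bA\bF_q\subset\bG$.

Fix $q$, and let $\cC^i\subset\cC$ be the subcategory generated by all the $\cT_{q,i}\la k\ra$. Put $\cC^i_{\leq k}=\cC^i\cap\cC_{\leq k}$. The element $\Delta$ preserves $\cC^i$ by Lemma~\ref{L:Tx}, and so does $\bH_{q,i}$. For $j\neq i$, the group $\bH_{q,j}$ fixes every object of $\cC^i$, since distinct tubes are orthogonal. By Lemma~\ref{L:semi}, we may let $\bF_{q,i}$ act on the thick subcategories of $\cC^i$, with $\Delta_i$ acting as $\Delta$. The action of $\bD_q$ on them then factors through the projection $\bD_q\to\bF_{q,i}$.

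For $x\in\sF_{q,i}$ we have
\begin{equation}\label{E:tubeact}
x\cdot\cC^i_{\leq0}=\la\cC^i_{\leq-1},\ \cT_{q,i}\cap x^\perp\ra.
\end{equation}
If $x$ is small, this follows from Lemma~\ref{L:Tx} by intersecting with $\cC^i$. If $x$ is big, with complement $y$ in $\sF_{q,i}$, then it acts as the element $\Delta y^{-1}=y^\perp$ of $\sN$. The same argument applies, because $(y^\perp)^\perp=\tau y=\cT_{q,i}\cap x^\perp$.

For $f=(f_1,\ldots,f_r)\in\bF_q$ we define
$$u_q(f)=\{G\in\cC\text{ rigid}\ |\ \Hom^*(G,f_i\cdot\cC^i_{\leq0})=0\text{ for all }i\}.$$

\begin{lem}\label{L:u}
The formula $u(af)=a(u_q(f))$, for $a\in\bA$ and $f\in\bF_q$, gives a well-defined extension of $u$. It satisfies $u(\gamma\Delta)=u(\gamma)\la-1\ra$, and for $x\in\sL$ we have
\begin{equation}\label{E:ux}
u(x)=\{G\in\cC_{\geq0}\text{ rigid}\ |\ G_0\in x\}.
\end{equation}
\end{lem}
\begin{proof}
We first show that $u_q(1)=u(1)$. One inclusion is clear. For the other, let $G\in u_q(1)$ be nonzero, and let $k$ be minimal with $G_k\neq0$. If $k\leq0$, then $G_k\in{}^\perp\cT_q$ by (\ref{E:low}). By Lemma~\ref{L:RR}, all its summands then come from tubes of rank one, contrary to Lemma~\ref{L:rigid}. So $G\in\cC_{\geq1}$.

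By construction, $u_q(hf)=h(u_q(f))$ for $h\in\bD_q$. By Proposition~\ref{P:tree} we have $\bA\cap\bF_q=\bD_q$, and $\bA\bF_q\cap\bA\bF_{q'}=\bA$ for $q\neq q'$. Hence $u$ is well defined. The formula for $u(\gamma\Delta)$ follows from $\Delta_i\cdot\cC^i_{\leq0}=\cC^i_{\leq0}\la-1\ra$.

For $x\in\sN$, equation (\ref{E:ux}) follows from Lemma~\ref{L:Tx}. Let $x$ be mixed of slope $q$. By (\ref{E:tubeact}), (\ref{E:low}) and the first paragraph, $u(x)$ consists of the rigid $G\in\cC_{\geq0}$ with $\Hom^*(G_0,\cT_q\cap x^\perp)=0$. Since $x$ has a small component, $\cT_q\cap x^\perp$ contains an imaginary sheaf. Lemmas~\ref{L:RR} and \ref{L:rigid} then force $G_0\in\cT_q$, and the condition becomes $G_0\in x$.
\end{proof}

\begin{lem}\label{L:meet}
Let $x,y\in\sL$ with $x\wedge y=0$. Suppose that $\gamma\in\bA$, or that $\gamma\in\bA\bF_q$ and $x,y\in\sF_q$. Then $u(\gamma x)\cap u(\gamma y)=u(\gamma)$.
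\end{lem}
\begin{proof}
In the first case we may take $\gamma=1$. For all $q$ and $i$, the subcategory $x\cap y\cap\cT_{q,i}$ belongs to $\sL$, and so is zero. Thus $x\cap y$ meets only tubes of rank one, and we conclude by (\ref{E:ux}) and Lemma~\ref{L:rigid}.

In the second case we may take $\gamma=f\in\bF_q$. The components of $x$ and $y$ satisfy $x_i\cap y_i=0$. By Lemma~\ref{L:tube}, their right orthogonals in $\cT_{q,i}$ therefore generate $\cT_{q,i}$. By (\ref{E:tubeact}), the subcategories $f_ix_i\cdot\cC^i_{\leq0}$ and $f_iy_i\cdot\cC^i_{\leq0}$ generate $f_i\cdot\cC^i_{\leq0}$. It remains to take orthogonals.
\end{proof}

\para{6.3} \textit{Proof of Theorem~\ref{T:graded}.} Let $\Delta^kx_1\cdots x_l$ be the normal form of $a$ in $\bG$. Put $\gamma_j=x_1\cdots x_j$. By Lemma~\ref{L:path}, the sets $u_j=u(\gamma_j)$ are defined. The hypothesis on $a$ gives
$$u_l=\Delta^{-k}(u(a))=u_0\la k\ra.$$
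We claim that $k\geq0$. This is clear if $l=0$, so let $l\geq1$.

For $1\leq j<l$ we have $\gamma_j\cdot\partial x_j=\gamma_{j-1}\Delta$ and $\partial x_j\wedge x_{j+1}=0$. Lemmas~\ref{L:path}, \ref{L:u} and \ref{L:meet} give
\begin{equation}\label{E:step}
u_{j+1}\cap u_{j-1}\la-1\ra=u_j.
\end{equation}
Together with (\ref{E:ux}), this shows that $u_0\subset u_1\subset\cdots\subset u_l$. Hence (\ref{E:step}) implies $u_{j+1}\cap u_0\la-1\ra\subset u_j$, and by descending induction
$$u_l\cap u_0\la-1\ra\subset u_1.$$
If $k<0$, the left-hand side equals $u_0\la-1\ra$, which contains $E_1,\ldots,E_n$. By (\ref{E:ux}) all the $E_i$ then lie in $x_1$. So $x_1=\Delta$, which is excluded. This proves the claim.

The same argument applies to $a^{-1}$. Length extends to a homomorphism $\bG\to\Z$, and it is nonnegative on both $a$ and $a^{-1}$. So it vanishes on $a$, and $k=l=0$. Since $\bA$ embeds in $\bG$, we get $a=1$.\qed

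\section{The ungraded case}

In this section we prove Theorem~\ref{T:ungraded}.

\para{7.1} Assume first that $\cB=B_d$ with $d\geq2$, so that $\pi(aE_i)\simeq\pi(E_i)$. Decompose a pair of inverse isomorphisms according to (\ref{E:coll}). This expresses the identity of $E_i$ in $\cC$ as a sum of maps, each factoring through some $aE_i\la k\ra[-k(d-2)]$. Both $E_i$ and $aE_i$ have only scalar endomorphisms. Hence there are integers $k_i$ with
$$aE_i\simeq E_i\la k_i\ra[-k_i(d-2)].$$
For $i>1$, the space $\Hom^*(E_1,E_i\la k\ra)$ is nonzero exactly when $k=0$. So all the $k_i$ have a common value $k$. Then $\Delta^ka$ preserves $\cC_{\geq1}$, and $a=\Delta^{-k}$ by Theorem~\ref{T:graded}. Lemma~\ref{L:Tx} now gives $\tau^{-k}\O\simeq\O[-k(d-2)]$. Thus $k(d-2)=0$ and $p$ divides $k$. This proves i), and also ii) in the absence of higher products.

\para{7.2} Now let $d=2$, and let $\cB$ have arbitrary products $m_k$. Let $R$ be the local ring $\C[t]_{(t)}$ and $K$ its fraction field. Define $\cB_R$ to be $B_2\otimes R$ with the products $t^{k-2}m_k$. Its special fibre is $B_2$. Its generic fibre is isomorphic to $\cB\otimes K$, by rescaling each degree by a power of $t$.

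A \textit{lift} of $G\in\cC_2$ is a twisted complex $G_R$ over $\cB_R$ with special fibre isomorphic to $G$. We write $G_K$ for its generic fibre. The higher products vanish on $\Lambda$ for degree reasons, so every object of $\cD$ has a lift.

Morphisms between lifts form bounded complexes of finite free $R$-modules. Nakayama's lemma therefore gives the following.
\begin{enumerate}
\item[$(*)$] If $\Hom^j(P,Q)=0$, then $\Hom^j(P_K,Q_K)=0$, and every element of $\Hom^{j-1}(P,Q)$ lifts to $\Hom^{j-1}(P_R,Q_R)$.
\end{enumerate}
Call $G\in\cC_2$ rigid if $\Hom^1(G,G)=0$. Any two lifts of a rigid object are isomorphic. Indeed, the identity lifts by $(*)$, and its cone has zero special fibre and so vanishes.

\para{7.3} A sheaf on $\Y$ with support on $\X$ is a sheaf $F$ on $\X$ with a nilpotent map $\theta:F\to\tau F$. The slope of $F$ defines a notion of stability for such pairs, with Harder-Narasimhan and Jordan-H\"older filtrations. If $(F,\theta)$ is stable, then $\theta$ is a nilpotent map between stable pairs of the same slope, so it is zero. Thus all stable objects come from $\cD$.

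Give the shift by $[j]$ of a semistable pair of slope $q$ the \textit{phase} $(j,q)$, and order phases lexicographically. Every object of $\cC_2$ is an iterated extension of semistable objects of decreasing phases, and there are no nonzero maps from a higher phase to a lower one.

\begin{lem}\label{L:lift}
Let $G\in\cC_2$ be rigid and nonzero, and let $S$ be a stable subobject of its Harder-Narasimhan factor of highest phase. There is an exact triangle $P\to G\to Q$, with $P=S^{\oplus b}$ for some $b\geq1$, with $Q$ rigid and with $\Hom^{\leq0}(P,Q)=0$. This triangle lifts to $R$, and the map $P_K\to G_K$ is nonzero.
\end{lem}
\begin{proof}
Let $P$ be the largest subobject of that factor which is an iterated extension of $S$, and let $Q$ be the cone of $P\to G$. Then $\Hom^{\leq0}(P,Q)=0$, and $\Hom^2(Q,P)=0$ by Serre duality. In the spectral sequence computing $\Hom^*(G,G)$, the term $\Hom^1(P,P)\oplus\Hom^1(Q,Q)$ therefore survives. So $P$ and $Q$ are rigid; this is Mukai's lemma, used here as in \cite{HMS}. Consequently $\chi(P,P)>0$, and hence $\chi(S,S)>0$. By (\ref{E:hom}), $S$ is exceptional in $\cD$ and rigid on $\Y$. Thus $P=S^{\oplus b}$, and $P$ lifts.

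By induction on the number of stable factors, $Q$ lifts. The connecting map $Q\to P[1]$ lifts by $(*)$, and so the triangle does. The object $P_K$ is nonzero since $\chi(P,P)\neq0$. If $P_K\to G_K$ were zero, then $P_K[1]$ would be a summand of $Q_K$. But $\Hom^{-1}(P_K,Q_K)=0$ by $(*)$.
\end{proof}

The dual statement, for a stable quotient of the factor of lowest phase, is proved in the same way.

\begin{prop}\label{P:spec}
Let $G\in\cC_2$ be rigid, and suppose that $G_K\simeq(E_i)_K$ for some lift of $G$. Then $G\simeq E_i$.
\end{prop}
\begin{proof}
The line bundle $E=E_i$ is stable. By uniqueness, the given lift is the one in Lemma~\ref{L:lift}. So $\Hom(S_K,E_K)\neq0$, and $\Hom(S,E)\neq0$ by $(*)$. Hence the highest phase of $G$ is at most that of $E$. Dually, its lowest phase is at least that of $E$. Thus $S$ and $E$ have the same phase, and $S\simeq E$.

Now $Q_K$ is the cone of a nonzero map $E_K^{\oplus b}\to E_K$, so $Q_K\simeq E_K^{\oplus(b-1)}[1]$. As $\Hom^{-1}(P_K,Q_K)=0$, we get $b=1$ and $Q_K=0$. If $Q$ were nonzero, Lemma~\ref{L:lift} would give a nonzero map to $Q_K$. So $Q=0$.
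\end{proof}

\para{7.4} The twists and their inverses are given by cones of evaluation and coevaluation maps. They are therefore defined over $\cB_R$ and commute with base change. Applying $w$ to $E_i$ over $\cB_R$ gives a lift of the rigid object $\pi(aE_i)$. By hypothesis, its generic fibre is isomorphic to $(E_i)_K$. So $\pi(aE_i)\simeq\pi(E_i)$ by Proposition~\ref{P:spec}, and Section 7.1 completes the proof of Theorem~\ref{T:ungraded}.\qed

\section{The Milnor fibre}

In this section we prove Theorem~\ref{T:main} and Corollary~\ref{C:main}.

\para{8.1} We use the $\Z$-graded Fukaya category of $W$ over $\C$. The Dehn twist in $V_i$ acts on the isomorphism classes of its objects as $T_{V_i}$ (\cite{Se1}, Corollary 17.17). The spheres $V_1,\ldots,V_n$ form a full exceptional sequence in the derived category of their directed subcategory, and changes of paths induce mutations (\cite{Se1}).

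By Futaki and Ueda \cite{FU}, this derived category is that of a tensor product of quivers of types $A_{p_1-1}$, $A_{p_2-1}$, $A_{p_3-1}$. For our weights it is equivalent to $\cD$ (\cite{KLM}, \cite{U}). By Proposition~\ref{P:exc}, we may choose the paths and the gradings so that $V_i$ corresponds to $E_i$. By Poincar\'e duality, the Floer cohomology algebra of $V_1,\ldots,V_n$ is then $B_d$.

Let $\cB$ be a minimal model of the full $A_\infty$-subcategory on these spheres. Seidel \cite{Se2} proved that for a double suspension, this subcategory is quasi-isomorphic to the trivial extension of the directed one. Hence we may take $\cB=B_d$ when $m\geq5$. We may also do so when $m=4$ in types $\widetilde E_7$ and $\widetilde E_8$, since $p_1=2$ there.

\para{8.2} Identify the Milnor lattice with $K_0(\cD)$ by $[V_i]\mapsto[E_i]$. Distinguished bases form one orbit under changes of paths and signs, and full exceptional sequences form one orbit under mutations and shifts. An exceptional object is determined up to shift by its class (see \cite{Me2}). So distinguished bases modulo signs correspond bijectively to full exceptional sequences modulo shifts.

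By Lemma~\ref{L:mer}, each full exceptional sequence thus has well-defined meridians, which change by (\ref{E:Hur}) under mutation. A term $E$ can be moved to the first position without changing its meridian. Two sequences beginning with $E$ are related by mutations of the other terms, by Proposition~\ref{P:exc} applied to ${}^\perp E$. Hence the meridian $g_E$ depends only on $E$.

Every exceptional pair begins some full exceptional sequence, so by (\ref{E:Hur}) the $g_E$ satisfy (\ref{E:dual}). We obtain a homomorphism
$$\phi:\bA\to\Art,\qquad a_E\mapsto g_E,$$
which is surjective by Lemma~\ref{L:mer}.

\para{8.3} \textit{Proof of Theorem~\ref{T:main}.} Since $\phi$ is surjective, it suffices to show that $\rho\phi$ is injective. Let $a$ be in its kernel, and write $a$ as a word $w$ in the $a_{E_i}^{\pm1}$. The corresponding product of Dehn twists is isotopic to the identity relative to the boundary. So it fixes each graded Lagrangian $V_i$ up to isomorphism, and $w(E_i)\simeq E_i$ over $\cB$. If $m\geq4$, Theorem~\ref{T:ungraded} i) gives $a=1$.

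If $m=3$, Theorem~\ref{T:ungraded} ii) shows that $a$ is a power of $\Delta$. Now $h=\rho\phi(\Delta)$ is the classical monodromy, and its variation operator $\mathrm{Var}_h:H_2(W,\partial W)\to H_2(W)$ is an isomorphism (\cite{AGV}, Chapter 2). For $k\geq1$ we have
$$\mathrm{Var}_{h^k}=(1+h_*+\cdots+h_*^{k-1})\,\mathrm{Var}_h.$$
The intersection form has a radical of rank two, on which $h_*$ is the identity. So $\mathrm{Var}_{h^k}\neq0$. Thus $h$ has infinite order, and $a=1$.\qed

\para{8.4} \textit{Proof of Corollary~\ref{C:main}.} The embedding is given by Proposition~\ref{P:tree}. By Theorem~\ref{T:graded}, we have $a=1$ if and only if $aE_i\simeq E_i$ in $\cC$ for all $i$. For three weights, $B_2$ and the twists are defined over $\Q$. So this condition is decided by computing minimal complexes of graded projective modules over a finite-dimensional $\Q$-algebra.

The element $\Delta^p$ is central because $\partial^{2p}=\tau^{-p}=1$, and it has infinite order. Conversely, let $a$ be central and put $G=aE_i$. Then $T_{E_i}G\simeq G\la-1\ra[-1]$. There is no nonzero map from $G$ to this object, so the triangle defining $T_{E_i}G$ splits. Hence $G\simeq E_i\la k_i\ra[s_i]$ for some $k_i$ and $s_i$. As in Section 7.1, it follows that $a=\Delta^{-k}$, with $\tau^{-k}\O$ a shift of $\O$. So $p$ divides $k$.\qed

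\section{A conjecture}

For $\widetilde E_6$ in four variables, Seidel's theorem does not identify $\cB$ with $B_3$. Nor does Section 7.3 apply, since it uses two-dimensional Serre duality. We have no proof in this case.

The cusp singularities $T_{p_1,p_2,p_3}$ correspond to weighted projective lines of genus greater than one. For these, Theorem~\ref{T:LM} fails, and with it the construction of Section 5. We nevertheless expect the following.

\begin{conj}
The symplectic monodromy is injective for $\widetilde E_6$ in four variables, and for every cusp singularity $T_{p_1,p_2,p_3}$ in at least three variables.
\end{conj}

\end{document}
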